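\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\newtheorem{example}[para]{\bf Example}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\B}{\mathfrak B}
\newcommand{\V}{\mathcal V}
\newcommand{\M}{\mathcal M}
\newcommand{\sgr}{\overline{\gr}\,}
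\newcommand{\sub}{\subset}

\begin{document}

\title[Parabolic induction of Banach representations]{On the parabolic induction of arbitrary admissible $p$-adic Banach representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract.} Let $G$ be a connected reductive $p$-adic group. We classify its irreducible admissible $p$-adic Banach representations, unitary or not, in terms of supercuspidal ones. We show that the parabolic induction of any irreducible admissible representation has finite length, and we determine its closed invariant subspaces. The main tool is a criterion which recognizes an induced Banach representation from highest weight vectors in modules over completed distribution algebras. It also shows that, over a base field other than $\Qp$, the analytic vectors of a supercuspidal representation are never assembled from finitely many locally analytic principal series.}

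\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Qp$ and $G$ the group of $F$-points of a connected reductive group. With complex coefficients, and also modulo $p$ \cite{AHHV}, the irreducible admissible representations of $G$ are described by inducing supercuspidal representations from Levi subgroups. This paper gives such a description for the admissible Banach representations of Schneider and Teitelbaum \cite{ST1}.

The known irreducibility criteria mostly concern inducing representations of finite dimension. Frommer \cite{Fr} and Orlik--Strauch \cite{OS1} deduced the irreducibility of a locally analytic principal series from that of a Verma module, and composition series were found in \cite{OS2}. On the Banach side there are Schneider's conjecture \cite{Sc}, the criterion of Ban and Hundley \cite{BH}, and the work of Abe and Herzig \cite{AH1}, \cite{AH2}. The latter authors obtained optimal criteria for $\GL_3$ and, with small restrictions on $p$, for unitary inducing representations of finite dimension. An infinite-dimensional unitary representation can be reduced modulo $p$, which settles some cases by \cite{AHHV}; see also \cite{HSS}. But a twist by a character, or a tensor product with an algebraic representation, usually destroys unitarity. Then $G$ does not act on the reduction, and Emerton's ordinary parts \cite{Em} are not defined.

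Call an irreducible admissible representation {\it supercuspidal} if it is not a subquotient of one induced from an irreducible admissible representation of a proper Levi subgroup. To a supercuspidal representation $\sigma$ of a standard Levi subgroup $M$ we attach a set $\Delta(\sigma)$ of simple roots. For split $G$ it consists of the simple roots $\alpha$ orthogonal to the roots of $M$ such that $\alpha^\vee(F^\times)$ acts on $\sigma$ by $t\mapsto\prod_\kappa\kappa(t)^{a_\kappa}$ with integers $a_\kappa\le 0$, where $\kappa$ runs through the embeddings of $F$.

\medskip
{\bf Main result:} {\it The continuous parabolic induction of $\sigma$ has length $2^{|\Delta(\sigma)|}$. Its constituents are generalized Steinberg representations $v_T(\sigma)$, indexed by the subsets $T\sub\Delta(\sigma)$. Every absolutely irreducible admissible Banach representation of $G$ is isomorphic to $v_T(\sigma)$ for a unique triple $(M,\sigma,T)$.}
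\medskip

There is no hypothesis on $p$, on the dimension of $\sigma$ or on its growth, and $\sigma$ need not have an infinitesimal character. The theorem yields a necessary and sufficient condition for the induction of {\it any} irreducible admissible representation to be irreducible, cf. Cor. \ref{criterion}. It says nothing about the construction of supercuspidal representations.

The proof does not use the classification modulo $p$. Its core is Theorem \ref{recog}, which shows that a Banach representation with enough highest weight vectors is a quotient of an induced one. This is an extension theorem across a locus of codimension two. It fails in codimension one, as the trianguline representations of $\GL_2(\Qp)$ show. In the section of examples we deduce that for $F\ne\Qp$ the principal series of \cite{OS1} never account for all analytic vectors of a supercuspidal representation.

Several ideas are borrowed. Decomposing submodules into weight spaces goes back to F\'eaux de Lacroix and is used in \cite{Fr}, \cite{OS1}. Distinguishing highest weight modules by their locally finite root vectors comes from \cite{OS2}. The comparison of graded modules near the boundary is in the spirit of \cite{ST2} and \cite{AW}, and Frobenius subalgebras are used in a related way in \cite{AWZ}. The appendix adapts Grothendieck's connectedness argument to microlocalizations.

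\medskip
{\it Notation.} By Weil restriction we regard $G$ as a group over $\Qp$. In particular, Lie algebras, dimensions and the word ``algebraic'' refer to $\Qp$. Representations are continuous representations on Banach spaces over a finite extension $E$ of $\Qp$, subrepresentations are closed, and $V'$ is the continuous dual of $V$.

\section{Distribution algebras and Banach representations}

\subsection{Admissible representations}\label{adm}
For a compact $p$-adic Lie group $H$ put $\Lambda(H)=\Zp[[H]][1/p]$. A representation $V$ of a $p$-adic Lie group is {\it admissible} if $V'$ is finitely generated over $\Lambda(H)$ for a compact open subgroup $H$. Admissible representations form an abelian category in which morphisms have closed image and descending chains of subobjects become stationary \cite{ST1}. The endomorphism algebra of a simple object is finite-dimensional \cite[Thm. 1.1]{DS}.

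We enlarge $E$ whenever this is convenient, and {\it irreducible} means admissible and absolutely topologically irreducible. Thus every non-zero admissible representation has an irreducible subrepresentation, and irreducible representations have central characters. The modules below carry a commuting action of $E$, which submodules must respect. We forget it when we form graded modules.

\subsection{Norms and completions}\label{norms}
Let $G_0=\exp\g_0$ be a uniform group whose Lie lattice satisfies $[\g_0,\g_0]\sub p^2\g_0$. Put $\g=\g_0[1/p]$, $G_k=\exp(p^k\g_0)$, $\Lambda^0=\Zp[[G_0]]$, $\Lambda=\Lambda(G_0)$ and $R=\Sym(\g_0/p\g_0)$. A {\it level} is an integer $c$ with
$$p^{m-1}(p-1)<c<p^m(p-1)$$
for some $m=m(c)\ge1$. Choose a basis $(Y_i)$ of $\g_0$ and put $b_i=\exp(Y_i)-1$. We give $\sum a_nb^n\in\Lambda$ the degree $\min(c\,v_p(a_n)+|n|)$ and the norm $p^{-\deg/c}$. This is one of the norms $\|\cdot\|_r$ of \cite[\S4]{ST2}, with $r\to1$ as $c\to\infty$. It is multiplicative and independent of the basis. Let $D_c$ be the completion of $\Lambda$. By \cite[4.5, 4.7, 4.9]{ST2} we have
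$$\gr\Lambda^0=R[\epsilon],\qquad \gr D_c=R[\epsilon^{\pm1}],$$
where $\epsilon$ is the symbol of $p$, and the maps $\Lambda\to D_c\to D_{c_0}$ are flat for $c\ge c_0$.

Let $Y\in\g_0\setminus p\g_0$ have image $\bar Y\in R$. The inequalities defining $m$ show that $\exp(p^kY)-1$ has symbol $\bar Y^{p^k}$ for $k\le m$, and that $p^mY=\log\exp(p^mY)$ has symbol $\bar Y^{p^m}$. Let $U_c$ be the closure of $U(\g)$ in $D_c$. It follows that $U_c$ is also the closure of $\Qp[G_m]$, that the ordered monomials in the $Y_i$ form an orthogonal basis of $U_c$, and that
$$\gr U_c=R^{p^m}[\epsilon^{\pm1}],\qquad D_c=\bigoplus_{g\in G_0/G_m}gU_c\,,$$
cf. \cite{Fr}, \cite[1.4.2]{Ko}. Submodules of finitely generated modules over these noetherian Banach algebras are closed. The norm of $Y$ depends only on $c$ and tends to infinity with $c$. Hence, if $U'$ is an algebra of the same kind for another lattice in $\g$, the identity of $U(\g)$ extends to a continuous map $U_c\to U'$ for large $c$.

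\subsection{Characteristic varieties}

\begin{para}\label{char}
Let $\M$ be finitely generated over $D_c$ or $U_c$. Choose a good filtration and set $\epsilon=1$ in $\gr\M$. We get a module $\sgr\M$ over $R$ or $R^{p^m}$. These rings have the same spectrum, the affine space dual to $\g_0/p\g_0$. The support of $\sgr\M$ is denoted by $\Ch(\M)$ and its dimension by $\dim\M$. The support and the multiplicities of its components do not depend on the filtration. For a subspace $\mathfrak a\sub\g$ let $\mathfrak a^\perp\sub\Spec R$ be the zero set of the image of $\mathfrak a\cap\g_0$.

For a finitely generated $\Lambda$-module $\V$ with lattice $\V^0$, let $\Ch(\V)$ be the support of $\gr(\V^0/p\V^0)$. It is a cone, it is independent of the lattice, and it does not change on restriction to $G_k$. We put
$$\V_c=D_c\otimes_\Lambda\V=U_c\otimes_{\Lambda(G_m)}\V .$$
For large $c$ the last expression defines an exact functor on modules over any fixed open subgroup.

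All our rings are Auslander regular, and a module of dimension $\delta$ has grade $j=\dim\g-\delta$. It is {\it pure} if it has no non-zero submodule of smaller dimension. Equivalently, $\Ext^i(\Ext^i(-,A),A)$ vanishes on it for $i\ne j$, where $A$ is the ring \cite{Bj}, \cite[Ch. III]{LvO}. A $D_c$-module is pure if and only if it is pure over $U_c$.
\end{para}

\begin{lemma}\label{large}
For all large $c$ the lattice $\V^0$ has a good filtration with graded module $\gr(\V^0/p\V^0)[\epsilon]$, and $\sgr\V_c\cong\gr(\V^0/p\V^0)$.
\end{lemma}

{\it Proof.} Take the first three terms $\bar F_2\to\bar F_1\to\bar F_0$ of a filtered free resolution of $\V^0/p\V^0$ whose graded complex is exact. Since $\V^0$ has no $p$-torsion, they lift to the first three terms $F_\bullet$ of a free resolution of $\V^0$. If $c$ exceeds all differences of degrees of basis vectors, then $\gr F_\bullet=(\gr\bar F_\bullet)[\epsilon]$. This is exact in the middle. So $F_1\to F_0$ is strict, over $\Lambda^0$ and over $D_c$, and the claim follows. \qed

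\medskip
Fix $\delta=\dim\V$. For a $D_c$-module $\M$ of dimension at most $\delta$, let $e(\M)$ be the degree of the $\delta$-dimensional cycle of $\sgr\M$. It is additive in exact sequences. It vanishes exactly when $\dim\M<\delta$, and then we call $\M$ {\it small}.

\begin{prop}\label{degree}
Let $c_0$ be large and $c\ge c_0$. For every subquotient $\M$ of $\V_c$ we have $e(D_{c_0}\otimes_{D_c}\M)=e(\M)$. If $\V$ is pure, then $\V_c$ is pure and $\V_c\to\V_{c_0}$ is injective.
\end{prop}

{\it Proof.} Write $\M=D_c^s/\mathcal J$, and let $R^s_{\le n}$ be the vectors of polynomial degree at most $n$. Choose $f_1,\dots,f_l\in\mathcal J$ whose symbols give a basis of $\sgr\mathcal J\cap R^s_{\le n}$. Every non-zero $f$ in their $\Qp$-span has a dominant term $a_\nu b^\nu$ with $|\nu|\le n$ at level $c$. In passing to level $c_0$, the norms of the terms with $|\nu|>n$ decrease at least as much as the norm of this term. So the symbol of $f$ at level $c_0$ still lies in $R^s_{\le n}$. The span has an orthogonal basis for the norm of level $c_0$, whence
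$$\dim\big(\sgr(D_{c_0}\mathcal J)\cap R^s_{\le n}\big)\ge l .$$
Comparing Hilbert functions gives $e(D_{c_0}\otimes\M)\le e(\M)$. For $\M=\V_c$ equality holds by Lemma \ref{large}. By flatness and additivity it holds for all subquotients.

Purity passes to $\V_c$ by flatness and the criterion in \ref{char}. The base change of the kernel of $\V_c\to\V_{c_0}$ is zero by flatness. So this kernel is small, hence zero. \qed

\begin{para}\label{hull}
{\it The hull.} Let $\V$ be pure of grade $j$. Put $\V^{0,\sharp}=\Ext^j(\Ext^j(\V^0,\Lambda^0),\Lambda^0)$ and $\V^\sharp=\V^{0,\sharp}[1/p]$. The module $\V^{0,\sharp}$ is pure and contains $\V^0$ with a cokernel of grade at least $j+2$ \cite{Bj}. The construction is functorial and does not change when $G_0$ is replaced by an open subgroup. The next result is proved in the appendix.
\end{para}

\begin{thm}\label{split}
Let $\V$ be pure of dimension $\delta$. Then $\Ch(\V)=\Ch(\V^\sharp)$ is equidimensional. Suppose its components are grouped into closed sets $Z_1,\dots,Z_s$ with $\dim(Z_i\cap Z_{i'})\le\delta-2$ for $i\neq i'$. Then $\V^\sharp=\bigoplus\V_i$, where $\V_i$ is the largest submodule with $\Ch(\V_i)\sub Z_i$. For every $k$, the projectors onto the $\V_i$ commute with all $\Lambda(G_k)$-linear endomorphisms and preserve the hull of every $\Zp[[G_k]]$-lattice in $\V$.
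\end{thm}

\section{Representations induced from a parabolic subgroup}

\subsection{The setting and the classification theorem}

\begin{para}\label{groups}
Fix a maximal split torus $S$ with Lie algebra $\mathfrak s$, a minimal parabolic subgroup containing it, and the corresponding set $\Delta$ of simple roots. For $J\sub\Delta$ let $P_J=M_JN_J$ be the standard parabolic subgroup and $\bar N_J$ the opposite unipotent radical. For $J\sub L\sub\Delta$ and a representation $\sigma$ of $M_J$, let $\Ind_J^L\sigma$ be the space of continuous $f:M_L\to\sigma$ with $f(qg)=qf(g)$ for $q\in P_J\cap M_L$. This functor is exact and transitive, and it preserves admissibility. We write $\Ind_J=\Ind_J^\Delta$. For $J=\Delta\setminus\{\alpha\}$ we write $P^\alpha=M^\alpha N^\alpha$ and $\Ind^\alpha$.

Let $K$ be a special parahoric subgroup for the apartment of $S$, and $K^+$ its pro-$p$ radical. It contains representatives of the Weyl group and acts transitively on each flag variety $G/Q$, cf. \cite{Ti}. The $K^+$-orbits in $G/Q$ are called {\it discs}. Choose a $K$-stable lattice $\g_0$ in the Lie algebra $\g$ of $G$ which is compatible with the decomposition into $S$-weight spaces and with the decomposition into the center and the simple ideals. We scale it so that \ref{norms} applies and $G_0\sub K^+$. Then $K$ normalizes $G_k$, $U_c$ and $D_c$.
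\end{para}

\begin{para}
{\it Finite vectors.} For $C\sub\Delta$ let $M'_C$ be the group generated by the root groups of $\pm C$, and $\g'_C$ its Lie algebra. It is the image of a simply connected semisimple group $\tilde M_C$ which is generated by its root groups \cite[II.4]{AHHV}. Let $\tilde Z_C$ be the minimal Levi subgroup of $\tilde M_C$. A vector is {\it $C$-finite} if its $M'_C$-translates span a space of finite dimension.

Finite-dimensional representations of $\tilde M_C$ are algebraic. Indeed, the derivative integrates to an algebraic representation. The two differ by a smooth representation whose kernel, being open and normal, contains the root groups. For an irreducible algebraic representation $\Xi$, let $\bar\Xi$ be its coinvariants under the standard maximal unipotent subgroup. This is an irreducible representation of $\tilde Z_C$ which determines $\Xi$.

Let $\sigma$ be a supercuspidal representation of $M_J$. We define $\Delta(\sigma)$ as the set of $\alpha\in\Delta\setminus J$ orthogonal to $J$ such that $\Ind_J^{J\cup\{\alpha\}}\sigma$ has a non-zero $\{\alpha\}$-finite vector. For $T\sub\Delta(\sigma)$ let $\sigma_T$ be the space of $T$-finite vectors in $\Ind_J^{J\cup T}\sigma$.
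\end{para}

\begin{lemma}\label{finite}
(i) Let $C$ be a connected component of $\Delta$. If an irreducible representation $\Pi$ of $G$ has a non-zero $C$-finite vector, then all its vectors are $C$-finite and it is not supercuspidal.

(ii) Let $T\sub\Delta(\sigma)$. There are an irreducible algebraic representation $\Xi$ of $\tilde M_T$ and a Banach space $\B$ such that $\sigma=\bar\Xi\otimes\B$ under $\tilde Z_T$ and $\sigma_T=\Xi\otimes\B$ under $\tilde M_T$. The space $\sigma_T$ is closed and irreducible, and its coinvariants under $N_J\cap M_{J\cup T}$ are $\sigma$.
\end{lemma}

{\it Proof.} (i) An isotypic component for $\tilde M_C$ is closed and $G$-stable, so $\Pi=\Xi\otimes\B$. Then $\Pi$ is already admissible over $M_{\Delta\setminus C}$, and so is its quotient $\tau=\bar\Xi\otimes\B$. A subrepresentation $\bar\Xi\otimes\B_1$ of $\tau$ gives the subrepresentation $\Xi\otimes\B_1$ of $\Pi$. Hence $\tau$ is irreducible, and $\Pi$ embeds in its induction.

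(ii) By Frobenius reciprocity $\sigma_T=\bigoplus_\Xi\Xi\otimes\Hom_{\tilde Z_T}(\bar\Xi,\sigma)$. The $\bar\Xi$-isotypic part of $\sigma$ is closed and $M_J$-stable. So at most one $\Xi$ occurs, and if one does, everything follows as in (i).

By the definition of $\Delta(\sigma)$, one does occur when $T=\{\alpha\}$. In general the normal subgroups $\tilde Z_\alpha$, $\alpha\in T$, generate $\tilde Z_T$ \cite[II.6--7]{AHHV}. So $\sigma$ contains a finite-dimensional $\tilde Z_T$-representation $\xi\neq0$. Take a lowest weight of its derivative. Each absolute simple coroot of $\tilde M_T$ lies in some $\tilde M_\alpha$, so this weight is integral and antidominant. Let $\Xi$ have this lowest weight. There is a non-zero map $\bar\Xi\to\xi$ which is linear for the Lie algebra. It commutes with each $\tilde Z_\alpha$, because this connected group acts algebraically on both sides. Hence it commutes with $\tilde Z_T$. \qed

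\medskip
Put $I_T=\Ind_{J\cup T}\sigma_T\sub\Ind_J\sigma$. Then $I_{T'}\sub I_T$ for $T\sub T'$, and we define
$$v_T(\sigma)=I_T\Big/\sum_{T\subsetneq T'\sub\Delta(\sigma)}I_{T'} .$$
The same objects for $M_L$ in place of $G$ are written $I_T^L$ and $v_T^L(\sigma)$. An {\it upper set} is a set $\mathcal U$ of subsets of $\Delta(\sigma)$ which is closed under enlarging its members.

\begin{thm}\label{main}
(i) Let $\sigma$ be a supercuspidal representation of $M_J$. The map $\mathcal U\mapsto\sum_{T\in\mathcal U}I_T$ is a bijection from the upper sets onto the subrepresentations of $\Ind_J\sigma$. In particular the $v_T(\sigma)$ are irreducible and are its composition factors.

(ii) Every irreducible representation of $G$ is isomorphic to some $v_T(\sigma)$, and it determines $J$, $T$ and the isomorphism class of $\sigma$.
\end{thm}

\subsection{Outline of the argument}
Suppose that a subrepresentation $V$ of $\Ind^\alpha\tau$ contains no function of small support. Then each constituent of $(V')_c$ is a highest weight module at two distant points of the flag variety. This forces $\g'_\alpha$ to act finitely on some highest weight vector (\ref{hw}). The bound on multiplicities from Lemma \ref{large} then determines the shape of the characteristic variety. Its pieces over different discs of another flag variety meet in codimension at least two. So the hull of $V'$ splits over that flag variety and is dual to an induced representation (\ref{rec}). In \ref{subs} and \ref{end} we play this off against supercuspidality.

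\subsection{Highest weight modules}\label{hw}

\begin{para}
Fix $\alpha\in\Delta$ and let $C$ be its connected component. The letter $\Gamma$ denotes either the empty set or a connected subset of $C$ containing $\alpha$. Put $\partial\emptyset=\{\alpha\}$. For $\Gamma\ne\emptyset$ let $\partial\Gamma$ be the set of simple roots outside $\Gamma$ which are adjacent to $\Gamma$. Put $Q_\Gamma=P_{\Delta\setminus\partial\Gamma}$ and $X_\Gamma=G/Q_\Gamma$. For $x=gQ_\Gamma$ let $\q_x$ be the Lie algebra of the stabilizer, $\n_x$ its nilradical, and
$$\h_x=\n_x+\Ad(g)\g'_\Gamma .$$
At the base point we use the index $\Gamma$ instead of $x$.

Let $z_\emptyset\in\mathfrak s\cap\g'_C$ be the fundamental coweight of $\alpha$, and let $z_\Gamma$ be the average of its conjugates under the Weyl group of $\Gamma$. Thus $z_\Gamma=z_\emptyset-\sum_{\gamma\in\Gamma}a_\gamma\gamma^\vee$ with all $a_\gamma>0$. So $z_\Gamma$ is positive on $\partial\Gamma$ and zero on the other simple roots. We scale these elements so that the roots take integer values on them.
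\end{para}

\begin{lemma}\label{position}
Let $x\in X_\Gamma$ and $y\in X_{\Gamma'}$.

(i) After translation by an element of $K$ we have $x=Q_\Gamma$ and $y=\bar nwQ_{\Gamma'}$. Here $\bar n\in K^+$ lies in the opposite unipotent radical of $Q_\Gamma$, and $w$ has minimal length in its double coset. If $\Gamma=\Gamma'$ and $x,y$ lie in different discs, then $w\ne1$. If $w\ne1$, then $\g_{-\beta}\sub w\n_{\Gamma'}$ for some $\beta\in\partial\Gamma$.

(ii) Suppose that $\Gamma'\not\sub\Gamma$, or that $\Gamma'=\Gamma$ and $x,y$ lie in different discs. Then $\h_y^\perp\cap\q_x^\perp$ has positive codimension in $\q_x^\perp$. The codimension is at least two if $\Gamma\ne\emptyset$ or $\dim\g_\alpha\ge2$.
\end{lemma}

{\it Proof.} (i) Combine the Bruhat decomposition of $K$ with the Iwahori decomposition relative to $Q_\Gamma$. By minimality of $w$, every root $\gamma>0$ with $w^{-1}\gamma<0$ satisfies $\g_{-\gamma}\sub\bar\n_\Gamma\cap w\n_{\Gamma'}$. If $w\neq1$, one such root is simple.

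(ii) Since $\Ad(\bar n)$ preserves $\bar\n_\Gamma\cap\g_0$, the codimension is at least $\dim(\bar\n_\Gamma\cap w\h_{\Gamma'})$. If $w$ has length at least two, we are done by the above.

If $w=s_\beta$, then $\beta\in\partial\Gamma\cap\partial\Gamma'$, and the intersection contains $\g_{-\beta}$. For $\Gamma'=\emptyset$ we have $\Gamma=\emptyset$ and $\beta=\alpha$. Otherwise the intersection also contains $\g_{-s_\beta\gamma}$, where $\gamma\in\Gamma'$ is adjacent to $\beta$.

If $w=1$, then $\Gamma'\not\sub\Gamma$. For $\Gamma=\emptyset$ the intersection contains $\g_{-\alpha}$. Otherwise there is $\beta\in\Gamma'\setminus\Gamma$ adjacent to some $\gamma\in\Gamma\cap\Gamma'$, and it contains $\g_{-\beta}$ and $\g_{-\beta-\gamma}$. \qed

\begin{para}\label{weights}
{\it Weight components.} Let $z\in\mathfrak s$ take non-negative integer values on $\Delta$, and let $\n$ be the positive part of $\g$ for $z$. Suppose that a vector $v$ in a finitely generated $U_c$-module satisfies $\n v=0$ and $zv=\lambda v$ with $\lambda\in E$. Use the orthogonal basis of $U_c$ given by monomials in weight vectors, with the factors from $\n$ on the right. Then every $u$ in the submodule generated by $v$ is a convergent sum
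$$u=\sum_{i\ge0}u_i,\qquad zu_i=(\lambda-i)u_i .$$
{\it Each $u_i$ is a limit of vectors in $E[z]u$.} To see this, approximate the characteristic function of $i+p^l\Zp$ by polynomials, evaluate them at $\lambda-z$, and let $l\to\infty$.
\end{para}

\begin{para}
{\it Types.} Let $x=gQ_\Gamma$. A non-zero vector is {\it primitive of type $(\Gamma,x)$} if it is killed by $\n_x$, is an eigenvector of $\Ad(g)z_\Gamma$ with eigenvalue in $E$, and is finite under $\Ad(g)\g'_\Gamma$. This does not depend on the choice of $g$. A finitely generated $U_c$-module {\it has type $(\Gamma,x)$} if it has a finite filtration whose quotients are generated by such vectors. The same definition applies over the algebras $gU_cg^{-1}$. Types are preserved by quotients, by extensions, and by base change along the maps of \ref{norms}.
\end{para}

\begin{prop}\label{types}
Let $\M$ have type $(\Gamma,x)$.

(i) Every submodule has type $(\Gamma,x)$. If it is non-zero, it contains a primitive vector of this type.

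(ii) If $c$ exceeds a bound depending only on $\g_0$, then $\Ch(\M)\sub\h_x^\perp$.

(iii) Suppose that $\M$ also has type $(\Gamma,y)$, with $y$ in another disc than $x$. Then $\M$ has a finite filtration whose quotients have types $(\Gamma\cup\{\beta\},x')$ with $\beta\in\partial\Gamma$.
\end{prop}

{\it Proof.} We may assume that $x$ is the base point and that $\M$ is generated by a primitive vector $v$. We apply \ref{weights} with $z=z_\Gamma$. The algebra $\g'_\Gamma$ is an ideal of the Levi algebra $\m$. So the closure of $U(\m)v$ is killed by an ideal of finite codimension in $U(\g'_\Gamma)$. Each weight space of $\M$ is obtained from this closure by applying a finite-dimensional weight space of $U(\bar\n_\Gamma)$. Therefore all weight vectors are $\h_x$-finite.

(i) A non-zero submodule contains weight vectors, and one with minimal $i$ is primitive. Now use noetherian induction.

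(ii) An element $Y\in\h_x\cap\g_0$ acts on the finite-dimensional space $U(\h_x)v$. Its eigenvalues are rational combinations of those of $\operatorname{ad}Y$ with bounded denominators, so they are bounded independently of $v$ and $Y$. Let $Y\notin p\g_0$ and let $c$ be large. Then the symbol of the characteristic polynomial, evaluated at $Y\in U_c$, is a unit times a power of $\bar Y$. So $\bar Y$ vanishes on $\Ch(\M)$.

(iii) By (i) and noetherian induction it suffices to find one primitive vector of the asserted kind. Put $x,y$ in the position of Lemma \ref{position} (i), and let $u\in\M$ be primitive of type $(\Gamma,y)$. For $Y\in\g_{-\beta}$ the vector $u$ is killed by $\Ad(\bar n)Y$, which is $Y$ plus terms of lower weight. So the first non-zero component $u_i$ is killed by $\g_{-\beta}$.

The elements of $\g$ acting locally finitely on $U(\g)u_i$ form a subalgebra, by the theorem of Fernando and Kac \cite[Cor. 2.7]{Fe}. Hence $u_i$ is finite under the algebra $\mathfrak k$ generated by $\h_\Gamma$, $z_\Gamma$ and $\g_{-\beta}$. Put $\Gamma'=\Gamma\cup\{\beta\}$. Then $\mathfrak k$ contains $\g'_{\Gamma'}$ and $z_{\Gamma'}$, and it is stable under the Weyl group of $\Gamma'$. Up to a positive factor $z_{\Gamma'}$ is the average of $z_\Gamma$ under this group. So every root of $\n_{\Gamma'}$ has a conjugate in $\n_\Gamma$, and $\n_{\Gamma'}\sub\mathfrak k$. The eigenvalues of $z_{\Gamma'}$ on $U(\mathfrak k)u_i$ lie in $E$ and are raised by $\n_{\Gamma'}$. This space therefore contains a primitive vector of type $(\Gamma',Q_{\Gamma'})$. \qed

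\begin{cor}\label{fine}
Fix $k$ and a level $c_0$. For all large $c$ the following holds. If a $U_c$-module $\M$ has types $(\Gamma,x)$ and $(\Gamma,y)$ with $y\notin G_kx$, then $U_{c_0}\otimes_{U_c}\M$ has a finite filtration whose quotients have types $(\Gamma\cup\{\beta\},x')$ with $\beta\in\partial\Gamma$.
\end{cor}

{\it Proof.} By $K$-conjugation we may assume $x=Q_\Gamma$. Choose $t\in S$ such that $tK^+t^{-1}x\sub G_kx$. Choose $c'$, and then $c$, so large that there are maps $U_c\to tU_{c'}t^{-1}\to U_{c_0}$. Apply the $t$-conjugate of Prop. \ref{types} (iii) over the middle algebra. \qed

\medskip
Let $V$ be an admissible representation of an open subgroup of $G$. We call it {\it $\alpha$-filtered} if, for all large $c$, the module $(V')_c$ has a finite filtration whose quotients have types. We call it {\it $\alpha$-degenerate} if these types can all be chosen with $\Gamma\ne\emptyset$. Both properties pass to subquotients and extensions.

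\subsection{Recognizing induced representations}\label{rec}
For an admissible representation $\rho$ of $G$, let $O(\rho)$ be the set of $\beta\in\Delta$ for which there is a non-zero map $\Ind^\beta\Theta\to\rho$ with $\Theta$ admissible. One can always take $\Theta$ irreducible: divide by the largest subrepresentation whose induction is killed, and pass to an irreducible subrepresentation. Thus $O(\rho)=\emptyset$ if $\rho$ is supercuspidal. If $\rho$ has finite length, each element of $O(\rho)$ lies in $O(\rho_1)$ for some constituent $\rho_1$.

We need a form of Mackey's imprimitivity theorem.

\begin{lemma}\label{mackey}
Let $Q$ be a parabolic subgroup and $V$ a representation of $G$. Let $A\mapsto e_A$ be a Boolean homomorphism from the open and closed subsets of $G/Q$ to uniformly bounded projectors on $V$, with $ge_Ag^{-1}=e_{gA}$. Then $V$ is continuously induced from a representation $\Theta$ of $Q$, in such a way that $e_A$ is multiplication by the characteristic function of $A$.
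\end{lemma}

{\it Proof.} Choose a $K$-invariant norm for which all $e_A$ have norm at most one. Let $\Theta$ be the quotient of $V$ by the closed span of the $e_AV$ with $A$ not containing the base point. The image $\bar v\in\Theta$ of $v$ has norm $\inf\|e_Av\|$, taken over the neighborhoods $A$ of the base point. By compactness, $v\mapsto(g\mapsto\overline{gv})$ is an isometry for the supremum norm over $K$. Its image is stable under locally constant functions and takes all values at each point. So the image is dense. \qed

\begin{thm}\label{recog}
Let $\Pi$ be irreducible and $\alpha$-filtered. Assume that $\Pi$ is $\alpha$-degenerate or that $\dim\g_\alpha\ge2$. Then the vectors of $\Pi$ are $C$-finite, or $O(\Pi)\cap C\ne\emptyset$.
\end{thm}

{\it Proof.} Put $\V=\Pi'$ and $\delta=\dim\V$. The largest submodule of smaller dimension is $G$-stable, so $\V$ is pure. If $\dim\g_\alpha=1$, the empty set is excluded as a value of $\Gamma$ in what follows.

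\medskip
{\it Step 1: heights.} Call a pure $D_c$-module of dimension $\delta$ {\it critical} if its proper quotients are small. The module $\V_c$ has a finite filtration with small or critical quotients. A critical subquotient $\M$ contains a primitive vector. Its {\it height} $h(\M)$ is the largest $|\Gamma|$ such that it contains a primitive vector $v$ of some type $(\Gamma,x)$. The module $D_cv=\sum_{g\in G_0}U_cgv$ is filtered by modules of types $(\Gamma,gx)$, and $\M/D_cv$ is small. By Prop. \ref{types} (i), all non-zero submodules of $\M$ have the same height. So the height is an invariant of the simple objects modulo small modules.

Let $e_n(c)$ be the total degree of the critical factors of $\V_c$ of height at least $n$. Let $c\ge c_0$, with $c_0$ large. By Prop. \ref{degree}, base change to level $c_0$ preserves degrees. The critical factors of $D_{c_0}\otimes\M$ have height at least $h(\M)$, since types are preserved. So $e_n(c)$ is non-increasing in $c$. After enlarging $c_0$ it is constant for every $n$. It follows that
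\begin{equation}\label{height}
\text{all critical factors of $D_{c_0}\otimes_{D_c}\M$ have height exactly $h(\M)$.}
\end{equation}

{\it Step 2: the shape of the components.} Let $c$ be large. Let $\M$ be a critical subquotient of $\V_c$, and $v\in\M$ primitive of type $(\Gamma,x)$ with $|\Gamma|=h(\M)$. We claim that each $\delta$-dimensional component $Z$ of $\Ch(\M)$ satisfies
\begin{equation}\label{shape}
Z\sub\h_x^\perp,\qquad Z+\q_x^\perp=Z .
\end{equation}
The inclusion follows from Prop. \ref{types} (ii), since $G_0$ acts trivially on $\g_0/p\g_0$. For the equality we may take for $x$ the base point. Fix an integer $k$, to be specified below independently of $c$. Let $c$ be so large that $k\le m(c)$ and that Cor. \ref{fine} applies.

Let $H=G_k(Q_\Gamma\cap G_0)$, let $D_c(H)$ be the closed span of $H$ in $D_c$, and put $\M_0=D_c(H)v$. The translate $g\M_0$ is filtered by modules of types $(\Gamma,x')$ with $x'\in G_kgx$. These orbits are distinct for distinct $g\in G_0/H$. Suppose that the sum of the $g\M_0$ is not direct. Then $\M$ contains a non-zero $U_c$-submodule filtered by modules which have two types as in Cor. \ref{fine}. The sum $\M_1$ of its $G_0$-translates is a $D_c$-submodule of the same kind. The module $D_{c_0}\otimes_{D_c}\M_1$ is not small, and it is a quotient of $U_{c_0}\otimes_{U_c}\M_1$. By Cor. \ref{fine} its critical factors have height greater than $|\Gamma|$. This contradicts (\ref{height}). Hence
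$$D_cv=D_c\otimes_{D_c(H)}\M_0 .$$

Let $X_1,\dots,X_n\in R$ come from a basis of $\bar\n_\Gamma\cap\g_0$. Let $R_k\sub R$ be generated by the image of $\q_x\cap\g_0$ and the $X_i^{p^k}$. An ordered basis of $H$ shows that $\sgr D_c(H)=R_k$. As $R$ is free over $R_k$, we get $\sgr D_cv=R\otimes_{R_k}\sgr\M_0$. Let $Z_k$ be the image of $Z$ in $\Spec R_k$, and write $\kappa(\cdot)$ for function fields. The ring $R\otimes_{R_k}\kappa(Z_k)$ is local, of dimension $p^{kn}$ over $\kappa(Z_k)$, with residue field $\kappa(Z)$. So the multiplicity of $Z$ in $\sgr\V_c$ is at least $p^{kn}/[\kappa(Z):\kappa(Z_k)]$.

Suppose that $Z+\q_x^\perp\ne Z$. Then $X_1,\dots,X_n$ satisfy a non-trivial polynomial relation on $Z$, of degree $d$ say, over the subfield generated by the image of $\q_x\cap\g_0$. Consequently $\kappa(Z)$ is spanned over $\kappa(Z_k)$ by the monomials with exponents less than $p^k$ which are not divisible by the leading monomial of this relation. There are at most $dp^{k(n-1)}$ of them. So the multiplicity is at least $p^k/d$.

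By Lemma \ref{large}, $Z$ is one of the finitely many components of $\Ch(\V)$, and its multiplicity does not depend on $c$. Thus $d$ is bounded, and a large $k$ gives a contradiction. This proves (\ref{shape}).

\medskip
{\it Step 3: projectors.} For a disc $A\sub X_\Gamma$, let $Z_A$ be the union of the components of $\Ch(\V)$ which satisfy (\ref{shape}) for some $x\in A$. By Step 2 these sets cover $\Ch(\V)$ as $\Gamma$ and $A$ vary. By Lemma \ref{position} (ii), two different ones meet in dimension at most $\delta-2$; if $\Gamma'\subsetneq\Gamma$, exchange the two roles. Theorem \ref{split} gives projectors $e_A$ on $\V^\sharp$ with sum $1$.

The group $G$ acts on $\V^\sharp$ by functoriality. Fix a $K$-stable lattice $\V^0$. For $g\in G$ the projector $ge_Ag^{-1}$ commutes with an open subgroup, and $g^{-1}\V^0$ is a lattice for an open subgroup. By Theorem \ref{split}, {\it the projectors $ge_Ag^{-1}$ commute with each other and all preserve $\V^{0,\sharp}$.}

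Suppose that $e=\prod_i g_ie_{A_i}g_i^{-1}$ is non-zero, where $A_i\sub X_{\Gamma_i}$. We claim that all $\Gamma_i$ are equal and that the sets $g_iA_i$ have a common point. We may assume that $|\Gamma_1|$ is maximal and that $g_1=1$. Choose large levels $c_i$, and then $c$, such that there are maps
$$U_c\longrightarrow g_iU_{c_i}g_i^{-1}\longrightarrow U_{c_0},$$
compatible with the congruence subgroups in these algebras, and such that $G_{m(c)}$ commutes with the given projectors. Since $\V^\sharp/\V$ is small, the $U_c$-module $\V_c\cap e\V_c^\sharp$ is non-zero. It is pure, so a non-zero submodule of it embeds in a critical subquotient of $\V_c$. We may take this subquotient to be generated by a primitive vector of maximal height. By Prop. \ref{types} (i) and Step 2, the module $\V_c\cap e\V^\sharp_c$ contains a primitive vector $v$ of a type $(\Gamma,x)$ such that the $\delta$-dimensional components of $\Ch(U_cv)$ satisfy (\ref{shape}). They lie in $Z_{A_1}$, so $\Gamma=\Gamma_1$.

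The injection $\V_c\to\V_{c_0}$ factors through the completion of $\V$ for $g_iU_{c_i}g_i^{-1}$. So $v$ has non-zero image there. Translating by $g_i^{-1}$ we obtain a primitive vector of type $(\Gamma_1,g_i^{-1}x)$ in $e_{A_i}\V^\sharp_{c_i}$. By purity it generates a module of dimension $\delta$. Hence some component of $Z_{A_i}$ lies in $\h_{g_i^{-1}x}^\perp$. Lemma \ref{position} (ii) gives first $\Gamma_1\sub\Gamma_i$, so that $\Gamma_1=\Gamma_i$, and then $g_i^{-1}x\in A_i$. This proves the claim.

The translates of discs separate points, so they generate the Boolean algebra of open and closed subsets of $\coprod_\Gamma X_\Gamma$. By the claim, $gA\mapsto ge_Ag^{-1}$ extends to a homomorphism on this algebra. Let $\Pi^\sharp$ be the admissible representation with dual $\V^\sharp$. It surjects onto $\Pi$, and by Lemma \ref{mackey} it is a direct sum of representations induced from the groups $Q_\Gamma$. Choose a summand which maps non-trivially to $\Pi$. It is induced from a representation $\Theta$ of $Q=Q_\Gamma=MN$.

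\medskip
{\it Step 4: the fiber.} Suppose first that $\Gamma=C$. Then $\Ch(\V)\sub(\g'_C)^\perp$. By the choice of $\g_0$, the representation $\Pi$ is admissible over the centralizer $G^C$ of $M'_C$. Let $\Pi_1\sub\Pi$ be irreducible under $G^C$. The space $\Hom_{G^C}(\Pi_1,\Pi)$ is finite-dimensional by \ref{adm}, and $M'_C$ acts on it. So $\Pi$ has non-zero $C$-finite vectors, and Lemma \ref{finite} (i) applies.

Now let $\Gamma\ne C$, so that $\partial\Gamma\ne\emptyset$. Divide $\Theta$ by the largest subrepresentation whose induction maps to zero in $\Pi$. It suffices to show that $\Theta$ is admissible over $M$ and that $\Theta^N\ne0$, for then $\partial\Gamma\sub O(\Pi)$ by transitivity of induction.

Put $Q_0=Q\cap G_0$ and $M_0=M\cap G_0$, and let $A$ be the disc of the base point. The representation of $G_0$ induced from $\Theta|_{Q_0}$ is a subquotient of $e_A\Pi^\sharp$. So $\Theta$ is admissible over $Q_0$, and the inverse image of $\Ch(\Theta')$ in $\Spec R$ lies in $Z_A$. For $x\in A$ we have $\g_0=(\n_x\cap\g_0)+(\bar\q\cap\g_0)$, where $\bar\q=\m+\bar\n$. Hence $Z_A\cap\bar\q^\perp=0$ and $\Ch(\Theta')\cap\m^\perp=0$.

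It follows that, for large $c$, the filtration of Lemma \ref{large} on a lattice of $\Theta'$ is good over $\Zp[[M_0]]$ as well as over $\Zp[[Q_0]]$. So $\Theta$ is admissible over $M$, and the completions $(\Theta')_c$ for the two groups coincide. Thus $\Theta$ has the same locally analytic vectors for $M$ and for $Q$, cf. \cite[Thm. 7.1]{ST2}.

Take a non-zero analytic vector $\theta$ in an irreducible $M$-subrepresentation. It is an eigenvector of an element $t\in S$ which is central in $M$ and strictly contracts $N$. Applying a root vector of $\n$ multiplies the eigenvalue by a number of absolute value at most $1/p$. Since $t^{-1}$ is bounded on $\Theta$, we reach after finitely many steps a non-zero analytic eigenvector killed by $\n$. It is fixed by an open subgroup of $N$ and by all $t$-conjugates of that subgroup, hence by $N$. \qed

\subsection{Subrepresentations of an induced representation}\label{subs}
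We keep $\alpha$ and $C$, and write $P^\alpha=MN$ and $\bar N_0=\bar N\cap G_0$. Fix $t\in S\cap M'_C$ which is central in $M$ and strictly contracts $\bar N_0$. We identify $C_c(\bar N,\tau)$ with the functions in $\Ind^\alpha\tau$ whose support is a compact subset of the big cell. As in \cite{Em}, the monoid $M^+$ of those $a\in M$ with $a\bar N_0a^{-1}\sub\bar N_0$ acts on $\bar N_0$-invariant vectors by the Hecke operators $h_a=\sum_{u\in\bar N_0/a\bar N_0a^{-1}}ua$. We have $h_a(1_{\bar N_0}\otimes\theta)=1_{\bar N_0}\otimes a\theta$.

\begin{prop}\label{cell}
Let $\tau\ne0$ be a finite direct sum of admissible representations of $M$ with central characters.

(i) $\Ind^\alpha\tau$ is $\alpha$-filtered, but not $\alpha$-degenerate.

(ii) Let $V\sub\Ind^\alpha\tau$ be closed and stable under $M'_C$ and an open subgroup of $G$. If $V\cap C_c(\bar N,\tau)=0$, then $V$ is $\alpha$-degenerate.

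(iii) If $\tau$ has a central character, every closed subspace $V_0\sub C(\bar N_0,\tau)$ stable under $\bar N_0$ and $t$ is of the form $C(\bar N_0,\tau_1)$.
\end{prop}

{\it Proof.} (i) Consider the functions supported in a disc $A$. Over any $\Lambda(G_k)$, their dual is generated by finitely many functionals which evaluate at points of $A$, each on one summand of $\tau$. So its completions are filtered by modules of types $(\emptyset,x)$ with $x\in A$.

The characteristic variety of $(\Ind^\alpha\tau)'$ contains the inverse image of $\Ch(\tau')$, hence the linear space $\q_\emptyset^\perp$. By Lemma \ref{position} (ii) this space is not contained in any $\h_y^\perp$ with $\Gamma\neq\emptyset$. Now use Prop. \ref{types} (ii).

(ii) Each disc $A$ lies in an $M'_C$-translate of the big cell. So $V$ embeds in the functions on the complement of $A$, and $V'$ is a quotient of their dual. Thus a subquotient of $(V')_c$ of type $(\emptyset,x)$ is filtered by modules which also have a type $(\emptyset,y)$ with $y$ outside the disc of $x$. Apply Prop. \ref{types} (iii).

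(iii) This is the contraction argument of \cite{Vi}, used in a similar way in \cite{AH2}. Up to a scalar, $t$ acts by contracting the argument. Let $\tau^0$ be a unit ball, and let $V_n$ be the image of $V_0\cap C(\bar N_0,\tau^0)$ in $C^\infty(\bar N_0,\tau^0/p^n)$. Let $\tau_n$ be the group of constants in $V_n$. Contracting and translating gives $C^\infty(\bar N_0,\tau_n)\sub V_n$. The quotient has no non-zero invariants under the pro-$p$ group $\bar N_0$, so it is zero. As $V_0$ is closed, it therefore contains $\phi\otimes f(u)$ for all $f\in V_0$, all $u\in\bar N_0$ and all continuous scalar functions $\phi$. The claim follows. \qed

\begin{cor}\label{tauV}
Let $\tau$ be admissible with a central character, and let $V$ be a subrepresentation of $\Ind^\alpha\tau$.

(i) There is a unique subrepresentation $\tau_V\sub\tau$ such that $\Ind^\alpha\tau_V\sub V$ with $\alpha$-degenerate quotient. It is the largest one whose induction lies in $V$, and $V\cap C_c(\bar N,\tau)=C_c(\bar N,\tau_V)$.

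(ii) If $\Pi$ is irreducible and $\alpha$-degenerate, then $\alpha\notin O(\Pi)$.
\end{cor}

{\it Proof.} (i) By Prop. \ref{cell} (iii) we have $V\cap C_c(\bar N,\tau)=C_c(\bar N,\tau_V)$ for a subrepresentation $\tau_V$, and this space generates $\Ind^\alpha\tau_V$. Apply Prop. \ref{cell} (ii) in $\Ind^\alpha(\tau/\tau_V)$. Uniqueness follows from Prop. \ref{cell} (i).

(ii) If $\Pi$ is a quotient of $\Ind^\alpha\tau$ with $\tau$ irreducible, then the kernel is $\alpha$-degenerate by (i). So $\Pi$ is not, by Prop. \ref{cell} (i). \qed

\begin{lemma}\label{jacquet}
Let $\rho$ be an admissible representation of $M_L$ with central character $\omega$. Then $O(\Ind_L\rho)\cap L\sub O(\rho)$.
\end{lemma}

{\it Proof.} Let $\beta\in L$. A non-zero map $\Ind^\beta\Theta\to\Ind_L\rho$ gives a non-zero $P_L$-map $\psi:\Ind^\beta\Theta\to\rho$. A point of the flag variety outside the closed $P_L$-orbit is moved by a one-parameter subgroup of $N_L$. So some subgroup $\Zp\sub N_L$ acts freely on a neighborhood of the point. The functions supported there form a space $C(\Zp,\B)$, on which the difference operator is surjective. Hence $\psi$ kills them, and it factors through restriction to the closed orbit.

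Choose $s\in S$ central in $M_L$ and strictly contracting $\bar N_L$. Both $N_L$ and $s$ act fiberwise over the closed orbit. So $\psi$ factors through $\Ind_{L\setminus\{\beta\}}^L\Theta_1$, where $\Theta_1$ is the largest Hausdorff quotient of $\Theta$ on which $N_L\cap M^\beta$ acts trivially and $s$ acts by $\omega(s)$.

It remains to see that $\Theta_1$ is admissible. Put $H=G_0\cap M^\beta=\bar N_1M_1N_1$, decomposed with respect to $P_L$. As $\Theta'$ is noetherian, there is a finitely generated $\Lambda(M_1)$-submodule $\mathcal W\sub\Theta_1'$ with $\Lambda(H)\mathcal W=\Lambda(H)\Theta_1'$. So any $\mu\in\Theta_1'$ is a finite sum $\sum\nu_i\mu_i$, with $\mu_i\in\mathcal W$ and with measures $\nu_i$ on $\bar N_1M_1$. Since $s$ acts by a scalar on $\Theta_1'$, we get $\mu=\sum(s^n\nu_is^{-n})\mu_i$ for all $n$. As $n\to\infty$ this converges weakly to $\sum\bar\nu_i\mu_i$, where $\bar\nu_i$ is the image of $\nu_i$ on $M_1$. Hence $\Theta_1'=\mathcal W$. \qed

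\begin{lemma}\label{descent}
Let $\Pi$ be an irreducible quotient of $\Ind^\alpha\tau$, with $\tau$ irreducible.

(i) $\Pi$ and $\alpha$ determine $\tau$ up to isomorphism.

(ii) $O(\Pi)\setminus C\sub O(\tau)$.
\end{lemma}

{\it Proof.} By Cor. \ref{tauV}, $\Pi$ is not $\alpha$-degenerate and $C(\bar N_0,\tau)$ embeds in it. Write $\iota(\theta)$ for the image of $1_{\bar N_0}\otimes\theta$.

(i) Let $\tau_2$ be a second choice and $V\sub\Ind^\alpha(\tau\oplus\tau_2)$ the fiber product over $\Pi$. It is not $\alpha$-degenerate, so $V_0=V\cap C(\bar N_0,\tau\oplus\tau_2)$ is non-zero. Both projections are injective on $V_0$. Their images are closed by admissibility over $G_0$, and they are stable under $\bar N_0$ and $M^+$. By Prop. \ref{cell} (iii) and irreducibility, both projections are surjective. Taking $\bar N_0$-invariants with their Hecke action gives $\tau\cong\tau_2$.

(ii) Let $\beta\notin C$ and let $\varphi:\Ind^\beta\Theta\to\Pi$ be non-zero, with $\Theta$ irreducible. The group $M'_C$ acts trivially on $G/P^\beta$. Let $A$ run through the $n=n(k)$ orbits of $G_k$ on $G/P^\beta$, and consider
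$$\Phi_k:\Ind^\beta\Theta\longrightarrow\Pi^n,\qquad f\mapsto(\varphi(1_Af))_A .$$
This map is $G_kM'_C$-equivariant. The kernels are $G_0$-stable and decrease with $k$. Their intersection is a proper $G$-stable subspace which is stable under all $1_A$, so it is zero. Hence $\Phi_k$ is a closed embedding for large $k$.

Its image surjects onto $\Pi$ and so is not $\alpha$-degenerate. Prop. \ref{cell}, applied to the inverse image in $\Ind^\alpha\tau^n$, shows that $\mathcal S_k=\Phi_k^{-1}(\iota(\tau)^n)$ is non-zero. These spaces decrease with $k$. They are stable under $M\cap G_0$, and they are admissible because they embed in $\tau^n$. So their intersection $\mathcal S$ is non-zero.

The space $\mathcal S$ consists of $\bar N_0$-invariant vectors. It is stable under all $1_A$ and all $h_a$, and $h_t$ acts on it by a scalar. So it is an admissible representation of $M$. By Lemma \ref{mackey} it is induced from $P^\beta\cap M$. The fiber is a subspace of $\Theta$, so $N^\beta$ acts trivially on it. Finally, $\iota^{-1}\varphi:\mathcal S\to\tau$ is non-zero and $M$-equivariant. \qed

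\subsection{Proof of the classification}\label{end}

\begin{lemma}\label{nofinite}
Suppose that $J\cup\Delta(\sigma)=\Delta$, and let $Y$ be a non-empty sum of representations $I_T$. Then $(\Ind_J\sigma)/Y$ has no non-zero $\Delta(\sigma)$-finite vector.
\end{lemma}

{\it Proof.} Put $H=\tilde M_{\Delta(\sigma)}$ and take $\Xi,\B$ as in Lemma \ref{finite}. Let $I^0$ be the representation of $H$ induced from $\bar\Xi$ on the minimal parabolic subgroup, and $X$ the flag variety. Under $H$ we have $\Ind_J\sigma=I^0\hat\otimes\B$ and $Y=Y^0\hat\otimes\B$ with $\Xi\sub Y^0$. Applying linear forms on $\B$, we see that it suffices to exclude a non-zero finite-dimensional subquotient $V_1/V_2$ of $I^0$ with $\Xi\sub V_2$.

We use the preceding constructions for $H$, and put $\V=(I^0)'$. The module $\V_c$ is generated over $U_c$ by the evaluation functionals at finitely many points $x$. Over the enveloping algebra, those at $x$ generate a quotient of a generalized Verma module whose simple quotient is $\Xi'$. Let $\mathcal R_x$ be the closure of the image of its maximal submodule, and $\mathcal R=\sum\mathcal R_x$. Then $\V_c/\mathcal R$ is a finite sum of copies of $\Xi'$.

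A simple finite-dimensional subquotient of $\mathcal R_x$ would be $\Xi'$, because of its infinitesimal character. This is impossible by \ref{weights}, since the top weight component of each element of $\mathcal R_x$ vanishes. So $\mathcal R$ has no non-zero finite-dimensional subquotient. For large $c$, the annihilators of $V_1$ and $V_2$ therefore generate different submodules of $\V_c/\mathcal R$.

The linear forms on $\V_c/\mathcal R$ are locally algebraic vectors of type $\Xi$ in $I^0$. Such vectors form the subspace $\Xi\otimes C^\infty(X)$. Thus $V_1$ and $V_2$ have different intersections with this subspace, and $C^\infty(X)/E$ has a non-zero finite-dimensional subquotient. But by Casselman's theorem the trivial representation occurs only once in $C^\infty(X)$, cf. \cite[Ch. X, \S4]{BW}. This is a contradiction. \qed

\medskip
{\it Proof of Theorem \ref{main}.} We use induction on $|\Delta|$, and we prove in addition that
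\begin{equation}\label{O}
O(v_T(\sigma))=\Delta\setminus(J\cup T).
\end{equation}
Part (i) and (\ref{O}) are clear for $J=\Delta$. In Steps 1--3 we assume $J\ne\Delta$ and put $L=J\cup\Delta(\sigma)$.

\medskip
{\it Step 1: surjectivity in (i).} Let $V\sub\Ind_J\sigma$ be a subrepresentation and $Y$ the sum of the $I_T$ contained in it. Suppose that $V\neq Y$, and choose an irreducible $\Pi\sub V/Y$.

For $\alpha\notin J$ write $\Ind_J\sigma=\Ind^\alpha\tau$. By induction $\tau_V$ is a sum of representations $I_T^{\Delta\setminus\{\alpha\}}$, so $\Ind^\alpha\tau_V\sub Y$. By Cor. \ref{tauV}, $\Pi$ is $\alpha$-degenerate and $\alpha\notin O(\Pi)$.

We have $Y=\Ind_LY^L$, so that $\Pi\sub\Ind_L\rho$ with $\rho=(\Ind_J^L\sigma)/Y^L$. If $L\ne\Delta$, then by induction the constituents of $\rho$ are among the $v_T^L(\sigma)$, and $O(\rho)\cap J=\emptyset$. Lemma \ref{jacquet} then gives $O(\Pi)=\emptyset$. If $L=\Delta$, the components of $\Delta$ which meet $\Delta\setminus J$ are disjoint from $J$. In both cases Theorem \ref{recog} shows that the vectors of $\Pi$ are $C$-finite for every component $C$ meeting $\Delta\setminus J$.

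Evaluation at $1$ now gives a non-zero $\Delta(\sigma)$-finite vector in $\rho$. By Lemma \ref{nofinite} we get $Y^L=0$, so $Y=0$ and $\Pi\sub\Ind_J\sigma$. Evaluate again and apply Lemma \ref{finite} (i) to $\sigma$. We find that the components $C$ above are disjoint from $J$. Restriction to $M_{J\cup\{\alpha\}}$ shows that every $\alpha\notin J$ lies in $\Delta(\sigma)$. Hence $\Pi=\sigma_{\Delta\setminus J}=I_{\Delta\setminus J}$, which contradicts $Y=0$.

\medskip
{\it Step 2: injectivity in (i).} If $\alpha\in T$, then $I_T$ is $\alpha$-degenerate. Indeed, for $f\in I_T$ and $g\in G$, the function $u\mapsto f(ug)$ on the root group of $-\alpha$ is polynomial. So $I_T$ contains no non-zero function with compact support in the big cell of $P^\alpha$, and Prop. \ref{cell} (ii) applies.

Now suppose that $I_T\sub Y=\sum_{T'\in\mathcal U}I_{T'}$. We must show that $T\in\mathcal U$. This is clear if $J\cup T=\Delta$. Otherwise choose $\alpha\notin J\cup T$. By the preceding remark and Cor. \ref{tauV}, $\tau_Y$ is the sum of the $I_{T'}^{\Delta\setminus\{\alpha\}}$ with $T'\in\mathcal U$ and $\alpha\notin T'$. It contains $I_T^{\Delta\setminus\{\alpha\}}$, so $T\in\mathcal U$ by induction. This proves (i).

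\medskip
{\it Step 3: proof of (\ref{O}).} Put $\Pi=v_T(\sigma)$. For $\alpha\notin J\cup T$ it is a quotient of $\Ind^\alpha v_T^{\Delta\setminus\{\alpha\}}(\sigma)$, so $\alpha\in O(\Pi)$. For $\alpha\in T$ it is $\alpha$-degenerate, so $\alpha\notin O(\Pi)$.

It remains to exclude $\beta\in J$. If $L\ne\Delta$, apply Lemma \ref{jacquet} and induction to $\Pi=\Ind_Lv_T^L(\sigma)$. If $J\cup T=\Delta$, apply Lemma \ref{jacquet} to $\Pi\sub\Ind_J\sigma$. In the remaining case $L=\Delta$, and there is an $\alpha\notin J\cup T$. It lies in another component than $\beta$, and we conclude by Lemma \ref{descent} (ii) and induction.

\medskip
{\it Step 4: proof of (ii).} Let $\Pi$ be irreducible and not supercuspidal. Then it is a subquotient of a representation induced from an irreducible representation of a proper Levi subgroup. By induction and transitivity it is a subquotient of some $\Ind_J\sigma$ with $\sigma$ supercuspidal. By (i) it is one of the $v_T(\sigma)$.

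By (\ref{O}), $\Pi$ determines $J\cup T$. If there is an $\alpha\notin J\cup T$, then $\Pi$ determines $v_T^{\Delta\setminus\{\alpha\}}(\sigma)$ by Lemma \ref{descent} (i), and we use induction. If $J\cup T=\Delta$, then $\Pi=\sigma_T$. By Lemma \ref{finite}, $T$ is then the union of the components $C$ for which $\Pi$ has non-zero $C$-finite vectors, and $\sigma=\Pi_{N_J}$. \qed

\begin{cor}\label{criterion}
Let $\tau$ be any irreducible representation of $M_L$, and write $\tau=v_T^L(\sigma)$. The constituents of $\Ind_L\tau$ are the $v_{T'}(\sigma)$ with $T'\cap L=T$, each occurring once. So $\Ind_L\tau$ has length $2^{|\Delta(\sigma)\setminus L|}$, and it is irreducible if and only if $\Delta(\sigma)\sub L$. In particular, parabolic induction preserves finite length of admissible representations.
\end{cor}

{\it Proof.} $\Ind_L\tau$ is the quotient of $I_T$ by the sum of the $I_{T'}$ with $T\subsetneq T'\sub\Delta(\sigma)\cap L$. \qed

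\begin{cor}
An irreducible representation $\Pi$ is supercuspidal if and only if $O(\Pi)=\emptyset$ and $\Pi$ has no non-zero $C$-finite vector for any component $C$ of $\Delta$.
\end{cor}

{\it Proof.} Combine Theorem \ref{main} (ii), formula (\ref{O}) and Lemma \ref{finite}. \qed

\section{Examples}

\subsection{General linear groups}

\begin{example}
Let $G=\GL_n(F)$ with the upper triangular Borel subgroup, and let $\sigma$ be a supercuspidal representation of $M=\prod\GL_{n_i}(F)$. A simple root is orthogonal to the roots of $M$ exactly when it separates two blocks of size one. These blocks act on $\sigma$ by characters $\chi_i$ and $\chi_{i+1}$. The root lies in $\Delta(\sigma)$ if and only if
$$\chi_i\chi_{i+1}^{-1}=\prod_\kappa\kappa^{a_\kappa}\qquad\text{with integers }a_\kappa\le0 .$$
When all blocks have size one, this is the condition found in \cite{AH2} for $n\le3$.

If no two adjacent blocks have size one, the induction of $\sigma\otimes\chi$ is irreducible for {\it every} continuous character $\chi$ of $M$. So all its non-zero invariant subspaces are dense, however reducible its smooth or locally analytic vectors may be.
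\end{example}

\begin{example}
Let $\Pi$ be the representation of $\GL_2(\Qp)$ attached to an absolutely irreducible two-dimensional Galois representation. It is unitary, and it is not a subquotient of a unitary principal series \cite{CDP}. Nor is it a quotient of a non-unitary one: the space $C(\bar N_0,E)$ would embed in $\Pi$, and $t$ acts on it as an isometry times the value of the inducing character. So $\Pi$ is supercuspidal. For arbitrary continuous characters $\chi_1,\chi_2$, the representations of $\GL_3(\Qp)$ induced from $(\Pi\otimes\chi_1\circ\det)\otimes\chi_2$ and from $\chi_2\otimes(\Pi\otimes\chi_1\circ\det)$ are therefore irreducible, and they are never isomorphic.
\end{example}

\subsection{Locally analytic principal series}

\begin{thm}
Suppose that $F\ne\Qp$, and let $P$ be a proper parabolic subgroup. Let $\Pi$ be an irreducible representation of $G$. Assume that its space $\Pi^{\rm an}$ of locally $\Qp$-analytic vectors has a finite filtration whose quotients are subquotients of locally analytic inductions from $P$ of finite-dimensional representations of the Levi quotient. Then $\Pi$ is not supercuspidal.
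\end{thm}

{\it Proof.} We may assume that $P\sub P^\alpha$ and that the inducing representations are irreducible. By \cite[Thm. 7.1]{ST2}, $(\Pi')_c$ is the base change to $D_c$ of the dual of $\Pi^{\rm an}$, and this base change is exact. The dual of each induction is generated over the distribution algebra of $G_0$ by finitely many evaluation functionals, cf. \cite[2.4]{OS1}. These are primitive of types $(\emptyset,x)$, so $\Pi$ is $\alpha$-filtered. Since $\dim\g_\alpha\ge[F:\Qp]\ge2$, Theorem \ref{recog} and Lemma \ref{finite} (i) apply. \qed

\medskip
For $G=\GL_2(F)$ with $F\neq\Qp$, such a representation $\Pi$ is thus a constituent of a continuous principal series. The hypothesis on $F$ is necessary. For a generic irreducible trianguline Galois representation, the analytic vectors of the associated representation of $\GL_2(\Qp)$ form an extension of two principal series \cite{Co}.

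\section{Appendix: splitting the hull of a pure module}

We prove Theorem \ref{split}. Put $\mathcal N=\V^{0,\sharp}$, and take $c$ so large that Lemma \ref{large} applies to $\mathcal N$. For every good filtration, the support of $\gr\mathcal N$ in $\Spec R[\epsilon]$ is then $\mathbb A^1\times\Ch(\V^\sharp)$.

\medskip
{\it Step 1: a filtration with pure graded module.} Write $\mathcal N=\Ext^j(\mathcal N_1,\Lambda^0)$, where $\mathcal N_1$ has grade $j$. Choose a filtered free resolution of $\mathcal N_1$ whose graded complex resolves $\gr\mathcal N_1$, and dualize it. The graded dual complex is exact in degrees less than $j$, so the differential into degree $j$ is strict. For the induced good filtration, $\mathcal F=\gr\mathcal N$ therefore embeds in $\Ext^j_{R[\epsilon]}(\gr\mathcal N_1,R[\epsilon])$. All associated primes of this module have height $j$, so the same holds for $\mathcal F$. Hence $\Ch(\V^\sharp)$ is equidimensional. It equals $\Ch(\V)$, because $\V^\sharp/\V$ is small.

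\medskip
{\it Step 2: microlocalization.} By induction we may assume that there are two sets $Z_1,Z_2$. Choose homogeneous generators of their two ideals in $R$, and call all of them $f_1,\dots,f_l$. The open sets $f_i\ne0$ cover the complement $\Omega$ of $\mathbb A^1\times(Z_1\cap Z_2)$.

For a homogeneous element $f$ let $\mathcal N_f$ be the microlocalization of $\mathcal N$ at the powers of $f$ \cite[Ch. IV]{LvO}. This is a complete filtered $\Lambda^0$-module with graded module $\mathcal F[1/f]$, and there are natural filtered maps $\mathcal N\to\mathcal N_f\to\mathcal N_{ff'}$. Put
$$\tilde{\mathcal N}=\ker\Big(\prod_i\mathcal N_{f_i}\longrightarrow\prod_{i<i'}\mathcal N_{f_if_{i'}}\Big),$$
with the induced filtration. It is complete, and
$$\mathcal F\sub\gr\tilde{\mathcal N}\sub H^0(\Omega,\mathcal F).$$
The complement of $\Omega$ has codimension at least two in each associated component of $\mathcal F$. So $H^0(\Omega,\mathcal F)$ is finitely generated \cite[5.11.1]{EGA}. It follows that $\tilde{\mathcal N}$ is finitely generated and pure, and that it contains $\mathcal N$ with a cokernel of grade at least $j+2$.

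Such a cokernel does not affect $\Ext^j(-,\Lambda^0)$. So $\tilde{\mathcal N}$ has the same hull as $\V^0$, namely $\mathcal N$. As a pure module embeds in its hull, we get $\tilde{\mathcal N}=\mathcal N$.

\medskip
{\it Step 3: the decomposition.} If $f_i$ vanishes on $Z_1$ and $f_{i'}$ vanishes on $Z_2$, then $\mathcal N_{f_if_{i'}}=0$. Hence $\tilde{\mathcal N}$ is the direct sum of two modules whose graded modules are supported in $\mathbb A^1\times Z_1$ and $\mathbb A^1\times Z_2$. Inverting $p$ gives $\V^\sharp=\V_1\oplus\V_2$ with $\Ch(\V_i)\sub Z_i$.

By purity, $\V_i$ is the largest $\Lambda(G_k)$-submodule with characteristic variety in $Z_i$, for every $k$. So it is preserved by all $\Lambda(G_k)$-linear endomorphisms. Finally, the argument above applies to any $\Zp[[G_k]]$-lattice in $\V$. By the maximality just noted, it splits the hull of that lattice along the same two summands. \qed

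\end{document}
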